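\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Claim}[Lemma]{Claim}
\newtheorem*{theorem}{Theorem}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\co}{\mathcal O}
\newcommand{\cc}{\mathcal C}
\newcommand{\cd}{\mathcal D}
\newcommand{\cn}{\mathcal N}
\newcommand{\cp}{\mathcal P}
\newcommand{\PH}{\operatorname{PH}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\interior}{\operatorname{interior}}

\begin{document}

\title[Finiteness of topological attractors]{Finiteness of topological attractors for partially hyperbolic diffeomorphisms with arbitrary center}
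\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $C^1$ diffeomorphisms having a strong unstable bundle, with no hypothesis on the dimension or the dynamics of the complementary bundle. For an open and dense set of them, we prove that finitely many periodic orbits have stable manifolds with dense union. Each of these maps has finitely many quasi-attractors, and its generic points have historic behavior.

For a generic diffeomorphism in this class, finitely many topological attractors account for the $\omega$-limit sets of a residual set of points. This is the topological form of the finiteness of attractors conjectured by Palis, for all partially hyperbolic systems in the $C^1$ topology.
\end{abstract}

\tableofcontents

\section{Introduction}

One would like to describe the future of most orbits of a dynamical system by a finite list of attractors. Palis \cite{Pa} conjectured that such a list exists for a dense set of systems, ``most'' being understood in the sense of Lebesgue measure. If ``most'' is understood in the sense of Baire, the relevant objects are the topological attractors of Milnor \cite{Mi}.

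Pinheiro \cite{Pi} gave general criteria for the existence and finiteness of topological attractors, and described the Birkhoff averages of generic points in their basins. The input of these criteria is that every open set, after iteration and possibly after saturation by stable sets, reaches a definite size. For partially hyperbolic diffeomorphisms, \cite{Pi} obtains this input by assuming that the center is non-uniformly expanded on a dense set. Likewise, the finiteness theorems for physical measures in \cite{ABV,BV} prescribe the sign of the central Lyapunov exponents.

Some hypothesis is needed. There are open sets in which a generic diffeomorphism has infinitely many sinks \cite{Ne}, or uncountably many quasi-attractors \cite{BD}. A strong unstable direction excludes sinks, but it does not by itself give finiteness: one can multiply a solenoid by a map with infinitely many sinks. Moreover, the center may carry robust homoclinic tangencies. In this way Bonatti, Li and Yang \cite{BLY} obtained locally generic partially hyperbolic diffeomorphisms with no transitive attracting set at all, and they raised the problem of the existence of attractors in the weaker sense of a locally residual basin.

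The closest result to ours is due to Crovisier, Potrie and Sambarino \cite{CPS}. They proved that finiteness of quasi-attractors is $C^1$ open and dense among partially hyperbolic diffeomorphisms whose center is \emph{one-dimensional}. Their proof uses the non-joint integrability of the strong foliations and the order along center curves. To our knowledge, for centers of higher dimension neither the finiteness nor the existence of topological attractors was known generically.

Here we settle both questions for every center. We only assume that some bundle is uniformly expanded and dominates the rest. We do not claim Palis' conjecture in its metric form: our statements concern the $C^1$ topology and Baire generic points, and they say nothing about physical measures.

The method differs from that of \cite{CPS}. A perturbation that oscillates at a small scale can add any small prescribed term to the derivative, except on thin slabs. Every strong unstable disk contains a point whose orbit avoids these slabs. Along such orbits we can therefore design the derivative. We first make it dominated with one-dimensional bundles. Then we remove the neutral exponents one at a time, at finer and finer scales.

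Several ingredients have known ancestors. Prescribing a derivative off thin slabs is the idea of Alberti's Lusin theorem for gradients \cite{Al}; slicing at small scales was used in $C^1$ dynamics by Avila and Bochi \cite{AB}. The creation of domination is a finitary version of Millionshchikov's theorem on integral separation \cite{Ml}, combined with Krieger's markers \cite{Kr}. The selection of orbits goes back to Ma\~n\'e \cite{Ma}, and we organize it like the hyperplane game of \cite{BFKRW}. Finding central expansion at one point of each strong unstable disk is the point of view of the property SH of Pujals and Sambarino \cite{PS}.

\section{Statement of main results}\label{SecStatements}

Let $M$ be a closed manifold of dimension $d\ge2$, and let $\Diff^1(M)$ be the space of its $C^1$ diffeomorphisms. A nonempty open set $U$ is a {\bf\em trapping region} for $f$ if $f(\overline U)\subset U$. The case $U=M$ is allowed. We write $\Lambda_f(U)=\bigcap_{n\ge0}f^n(U)$.

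A compact invariant set is {\bf\em partially hyperbolic} if over it there are a continuous invariant splitting $TM=E^{cs}\oplus E^{uu}$, into nontrivial bundles of constant dimension, and $n\ge1$ such that
$$\|Df^n v\|\ge2\max\{1,\|Df^n v'\|\}$$
for all unit vectors $v\in E^{uu}$ and $v'\in E^{cs}$ at the same point. Nothing else is asked of $E^{cs}$. Let $\PH(U)$ be the open set of all $f\in\Diff^1(M)$ such that $U$ is a trapping region and $\Lambda_f(U)$ is partially hyperbolic.

Our main result, Theorem~\ref{MainA} below, concerns the stable manifolds of periodic orbits.

\begin{maintheorem}\label{MainA}
There is an open and dense set $\cd\subset\PH(U)$ such that every $f\in\cd$ has finitely many hyperbolic periodic orbits $\co_1,\dots,\co_\ell$ for which
$$W^s(\co_1)\cup\cdots\cup W^s(\co_\ell)\ \text{ is dense in }U.$$
The orbits can be chosen so that their continuations have the same property for all maps close to $f$.
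\end{maintheorem}

The {\bf\em basin} of a compact set $A$ is $\beta_f(A)=\{x\,;\,\omega_f(x)\subset A\}$. We call $A$ a {\bf\em topological attractor} if $\beta_f(A)$ is not meager and neither is $\beta_f(A)\setminus\beta_f(A')$, for any compact $A'\subsetneq A$. A {\bf\em quasi-attractor} is a chain recurrence class that is the intersection of a decreasing sequence of trapping regions. A point has {\bf\em historic behavior} if the Birkhoff averages of some continuous function diverge along its orbit.

The next theorem holds for every map in $\cd$, not only for generic ones.

\begin{maintheorem}\label{MainB}
Let $f\in\cd$, and let $\co_1,\dots,\co_\ell$ be as above.
\begin{enumerate}
\item Every trapping region, quasi-attractor or topological attractor contained in $U$ contains some $\co_j$. In particular, $U$ contains at most $\ell$ quasi-attractors, and at most $\ell$ pairwise disjoint topological attractors.
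\item A residual set of points of $U$ has historic behavior.
\end{enumerate}
\end{maintheorem}

For generic diffeomorphisms we get a complete decomposition.

\begin{maintheorem}\label{MainC}
For $f$ in a residual subset of $\PH(U)$, there are finitely many topological attractors $A_1,\dots,A_k\subset U$ and disjoint open sets $B_j\supset A_j$ such that:
\begin{enumerate}
\item $B_1\cup\cdots\cup B_k$ is dense in $U$;
\item $\omega_f(x)=A_j$ for a residual set of points $x\in B_j$;
\item each $A_j$ is a homoclinic class and a quasi-attractor.
\end{enumerate}
\end{maintheorem}

By \cite{BLY}, one cannot ask that $A_j$ attract a whole neighborhood. As the theorems are local in $M$, they also give information on arbitrary generic diffeomorphisms.

\begin{maincorollary}\label{MainD}
For $f$ in a residual subset of $\Diff^1(M)$, every partially hyperbolic quasi-attractor $A$ is a homoclinic class and a topological attractor. It has a neighborhood that meets no other quasi-attractor, in which generic points have historic behavior and satisfy $\omega_f(x)=A$.
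\end{maincorollary}

Historic behavior of generic points outside the basins of sinks was proved in \cite{ABC} for generic tame diffeomorphisms. No tameness is assumed here.

\subsection{Organization of the text}
Section~\ref{SecRipples} fixes the constants and introduces the perturbations. In Section~\ref{SecDom} we build a region along whose orbits the derivative is dominated in every dimension. In Section~\ref{SecAvoid} we show that every unstable disk contains an orbit that remains in this region and avoids further thin sets. Section~\ref{SecNeutral} removes the neutral exponents, and Section~\ref{SecProofs} proves the theorems above. The Appendix contains three elementary lemmas.

\section{Ripples and plaques}\label{SecRipples}

By the Kupka--Smale theorem, the $C^\infty$ maps with only hyperbolic periodic points are dense in $\PH(U)$. We fix such a map $f$ and set $u=\dim E^{uu}$. Our task is to find, arbitrarily close to $f$, an open set of maps satisfying Theorem~\ref{MainA}.

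We use freely the standard theory of dominated splittings and strong unstable manifolds \cite{BDV,HPS}. Choose a smooth adapted metric, a compact neighborhood $W\subset U$ of $\Lambda_f(U)$ with $f(W)\subset\interior W$, a continuous extension of $E^{uu}$ to a neighborhood of $W$, and a narrow cone field $\cc$ around it. There are constants $1<\lambda<\mu$ such that every map $C^1$-close to $f$ preserves $\cc$ over $W$, expands its vectors by at least $\lambda$, and is $\mu$-Lipschitz together with its inverse. A {\bf\em $u$-disk} is a $u$-dimensional $C^1$ disk in $\interior W$ tangent to $\cc$.

For nearby points we write $y-x=\exp_x^{-1}(y)$, and we identify their tangent spaces by parallel transport.

\subsection{Combs and ripples}
A {\bf\em comb} over a compact set is a finite family $(V_i,\psi_i,v_i)$, where $V_i$ is open, $\psi_i$ is a smooth function near $\overline{V_i}$, and $v_i$ is a smooth vector field compactly supported in $V_i$, such that
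\begin{equation}\label{EqComb}
\sum_i v_i\otimes d\psi_i=\Id\quad\text{near that compact set.}
\end{equation}
Combs are obtained from coordinate charts and a partition of unity.

Cover $W$ by finitely many open coordinate cubes $(0,1)^d$, so that on the closure of each cube no coordinate differential vanishes on $E^{uu}$. This gives the {\bf\em coarse comb} over $W$. The letter $C$ denotes constants depending only on $f$, $W$, $\cc$ and the coarse comb.

Let $C_0$ be a large constant of this kind, larger than the finitely many constants against which it is compared in Section~\ref{SecAvoid}. Fix $n_0$, and then $\beta$ and $\varepsilon$, by
\begin{equation}\label{EqConst}
C_0n_0\lambda^{-n_0}<1,\qquad \beta=\lambda^{-n_0},\qquad \varepsilon=\frac{\beta}{C_0^2\mu^{n_0}}.
\end{equation}
The {\bf\em slabs} of a comb at scale $s>0$ form the open set
$$S(s)=\bigcup_i\{x\in V_i\,;\,\dist(\psi_i(x),s\ZZ)<\varepsilon s\}.$$

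Fix a smooth $1$-periodic function $\varsigma$ with $|\varsigma|\le1$ and with $\varsigma'=1$ at distance at least $\varepsilon/2$ from $\ZZ$. Given a smooth field $B$ of endomorphisms of $TM$, the {\bf\em ripple} with coefficient $B$ at scale $s$ is
$$h(x)=\exp_x\Big(s\sum_i\varsigma\big(\psi_i(x)/s\big)\,B(x)v_i(x)\Big).$$
The following facts are obtained by differentiation. They hold for small $s$, with a constant $c$ depending only on the comb and on $\varsigma$.
\begin{enumerate}
\item[(R1)] If $\|B\|\le\gamma$ and $\|\nabla B\|\le C\gamma/s$, then $d_{C^0}(h,\Id)\le c\gamma s$ and $d_{C^1}(h,\Id)\le c\gamma$. Thus $h$ is a diffeomorphism if $\gamma$ is small.
\item[(R2)] Outside $S(s)$, where \eqref{EqComb} holds, $Dh=\Id+B+O\big(s(1+\|\nabla B\|)\big)$.
\item[(R3)] If $\|B\|\le\gamma$ and $B$ does not depend on $s$, then also $d_{C^2}(h,\Id)\le c\gamma/s$.
\end{enumerate}
We say that a diffeomorphism $h$ has {\bf\em size $(\eta,s)$} if $d_{C^j}(h,\Id)\le\eta s^{1-j}$ for $j=0,1,2$.

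\subsection{Plaques}
The first ripple will have a small scale $w$. Put
$$r=\frac{w}{C_0\mu^{n_0}}.$$
Let $g'$ be close to $f$ and let $D$ be a $u$-disk. A {\bf\em plaque at time $T$} is a closed ball $\Delta$ of radius $r$ in $g'^T(D)$, for the induced metric, at distance at least $r$ from the boundary of $g'^T(D)$. The time $T$ is always taken large.

Denote the center of $\Delta$ by $x$, let $F=T_x\Delta$, and let $\pi(y)$ be the orthogonal projection of $y-x$ on $F$. Then $\pi:\Delta\to F$ is bi-Lipschitz with constant close to $1$. A subset of $\Delta$ is {\bf\em thin} if it is contained in
$$\{y\,;\,|\ell(\pi y)-a|\le2\beta\|\ell\|r\}$$
for some real number $a$ and some nonzero linear form $\ell$ on $F$.

Lemma~\ref{LemForward} below says that the coordinates of future points are almost affine on a plaque. It matters that $\delta$ does not depend on $L$.

\begin{Lemma}\label{LemForward}
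If $\delta>0$ is small enough, the following holds for every $L\ge0$ and all $w$ small in terms of $L$. Suppose that $d_{C^1}(g',f)\le\delta$ and $d_{C^0}(g',f)\le\delta w$. Let $\Delta$ be a plaque, $0\le t\le L$, and suppose that $g'^t(\Delta)$ meets a small fixed neighborhood of a cube $\overline{V_i}$ of the coarse comb. Then there is a linear form $\ell$ on $F$ such that $\|\ell\|\ge\lambda^t/C$ and
$$|\psi_i(g'^ty)-\psi_i(g'^tx)-\ell(\pi y)|\le\beta\|\ell\|r\quad\text{for all }y\in\Delta.$$
\end{Lemma}

\begin{proof}
Given $\theta>0$, if $\delta$ is small and $T$ is large then the iterates of $\Delta$ are tangent to the cone of aperture $\theta$ around $E^{uu}$. Put $x_\tau=g'^\tau x$, $A_\tau=Df(x_\tau)$ and
$$\xi_\tau=d\psi_i(x_t)\circ A_{t-1}\cdots A_\tau,\qquad \ell=\xi_0|_F.$$

The sequence $(A_\tau)$ has a dominated splitting whose expanding part is $F_\tau=A_{\tau-1}\cdots A_0F$. As $d\psi_i$ is uniformly nonzero on $F_t$, domination gives $\|\xi_\tau\|\le C\|\xi_\tau|_{F_\tau}\|$. Expansion gives $\|\xi_\tau|_{F_\tau}\|\le\lambda^{-\tau}\|\ell\|$. Hence
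$$\|\xi_\tau\|\le C\lambda^{-\tau}\|\ell\|,$$
and the case $\tau=t$ shows that $\|\ell\|\ge\lambda^t/C$.

The vectors $z_\tau=g'^\tau y-x_\tau$ satisfy $z_0=\pi y+O(\theta r)$ and
$$|z_{\tau+1}-A_\tau z_\tau|\le C\delta w+C\mu^{2L}r^2.$$
Apply $\xi_{\tau+1}$ and sum over $\tau$. The error in the statement is then at most
$$C\big(\theta+\delta w/r+\mu^{2L}r\big)\|\ell\|r.$$
The ratio $w/r$ is fixed. So we choose first $\theta$ and $\delta$, and then $w$.
\end{proof}

We fix such a $\delta$, as small as we wish. Every map considered below will be within $\delta$ of $f$ in the $C^1$ distance, and within $\delta w$ in the $C^0$ distance.

\section{Creating domination}\label{SecDom}

Let $w_0>w$ be a second small scale, with $1/w_0$ an integer. Using the coarse comb, define the {\bf\em walls}
$$\Sigma=\bigcup_i\{x\in\overline{V_i}\,;\,\psi_i(x)\in w_0\ZZ\}.$$
They contain the faces of all cubes. Two points of $\bigcup_i\overline{V_i}\setminus\Sigma$ are in the same {\bf\em atom} if they belong to the same cubes and, in these, have the same integer parts $\lfloor\psi_i/w_0\rfloor$. Atoms have diameter at most $Cw_0$. A ball that meets $W$ and misses $\Sigma$ lies in a single atom.

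\begin{Proposition}\label{PropDom}
There are a finite set $\Pi\subset M$ and constants $R,K,K',C_*\ge1$, $\kappa<1$, $\eta_*>0$ such that, for all sufficiently small $w<w_0$, there are a $C^\infty$ diffeomorphism $g$ and a compact set $G\subset W$ with the following properties.
\begin{enumerate}
\item $d_{C^1}(g,f)\le\delta/2$ and $d_{C^0}(g,f)\le\delta w/2$.
\item Let $(x_\tau)_{|\tau|\le R}$ be a $w$-pseudo-orbit of $f$ in $W$ that stays at distance at least $2Kw$ from $\Sigma$, and at least $2K(w+K'w_0)$ from $\Pi$. If $x_0$ is not in the coarse slabs $S(w)$, then $x_0\in G$.
\item Let $(x_\tau)$ be a finite or infinite $w$-pseudo-orbit of $f$ in $G$, and let $A_\tau:T_{x_\tau}M\to T_{x_{\tau+1}}M$ be within $\eta_*$ of $Dg(x_\tau)$. Then $(A_\tau)$ preserves a splitting into lines $E_1\oplus\cdots\oplus E_d$, whose projections have norm at most $C_*$, and any product $P$ of $n$ consecutive maps $A_\tau$ satisfies
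$$\|P|_{E_{j+1}}\|\le C_*\kappa^n\|P|_{E_j}\|.$$
\item There is a neighborhood of $G$ such that, if $x$ and $y$ lie in a connected subset of it of diameter at most $w$, then
$$|g(y)-g(x)-Dg(x)(y-x)|\le C_*|y-x|^2.$$
\end{enumerate}
\end{Proposition}

\begin{proof}
Choose $\gamma\in(0,1)$ so that $c\gamma$ in (R1) is much smaller than $\delta$. Let $\alpha,\Gamma$ be given by Lemma~\ref{LemJunction} for $\gamma/3$. Let $N$ be given by Lemma~\ref{LemGaps} for $\gamma/3$ and $\Gamma$. Let $\Pi$ be the set of periodic points of $f$ of period less than $N$.

\smallskip
\noindent\emph{Columns.} The points of $\Pi$ are hyperbolic. So $\Pi$ is finite, and $d(x,f^jx)$ is at least a fixed multiple of $\min\{1,\dist(x,\Pi)\}$ for $1\le j<N$. Call an atom \emph{regular} if it contains a point at distance at least $K'w_0$ from $\Pi$. If the constant $K'$ is large, no regular atom meets its own $j$-th image, for $1\le j<N$.

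Join two regular atoms when one meets the $j$-th image of the other, for some $1\le j<N$. This graph has no loops, and its degree is bounded independently of $w_0$. So it has a proper coloring with a number $\chi$ of colors independent of $w_0$.

Along an $f$-orbit that visits only regular atoms, equal colors are at least $N$ steps apart. Lemma~\ref{LemMarkers} gives markers, at consecutive distances between $N$ and $2N-1$. We call the sequence of atoms from one marker to the next, both included, a \emph{column}. Put $R=(\chi+4)N$. The atoms visited at times $-R,\dots,R$ determine the column containing the step from time $0$ to time $1$, the position of that step in the column, and the preceding column.

Choose $K$ so large that $K>3\mu^R$ and that $w$-pseudo-orbits of length $R+1$, forward or backward, stay within $Kw/2$ of true orbits. Let $G$ be the set of $x\in W\setminus S(w)$ such that, for all $|j|\le R$,
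$$f^jx\in\textstyle\bigcup_i\overline{V_i},\qquad\dist(f^jx,\Sigma)\ge Kw,\qquad\dist(f^jx,\Pi)\ge K'w_0.$$
This set is compact and satisfies item (2). The \emph{word} of $x$, that is, the sequence of atoms of $f^jx$ for $|j|\le R$, is well defined and locally constant on the $3w$-neighborhood of $G$.

\smallskip
\noindent\emph{The coefficient.} Choose a base point $p_a$ in each atom $a$, and identify the tangent spaces over $a$ with $T_{p_a}M$ by radial parallel transport. For consecutive atoms $a,a'$ of a column, regard $Df(p_a)$ as a map $T_{p_a}M\to T_{p_{a'}}M$.

For each possible column, apply Lemma~\ref{LemGaps} to these maps. We get corrections within $\gamma/3$ of the identity, and a corrected product whose consecutive singular values have ratios at least $\Gamma$. For each possible pair of consecutive columns, choose a rotation $\Theta$ as in Lemma~\ref{LemJunction}(1) for the two corrected products. Insert it before the first correction of the second column. This changes neither the singular values nor the image singular flag of the second product.

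In this way each word determines a total correction $\Id+B_0(x)$ at time $0$, with $\|B_0(x)\|\le\gamma$. Multiply $B_0$ by a cutoff function that is $1$ on the $w$-neighborhood of $G$, vanishes outside the $2w$-neighborhood, and has gradient at most $C/w$. Call the result $B$. Let $h$ be the ripple of the coarse comb with coefficient $B$ at scale $w$, and put $g=f\circ h$. Item (1) follows from (R1).

\smallskip
\noindent\emph{Domination.} Consider a $w$-pseudo-orbit in $G$. By the choice of $K$, the words of consecutive points agree where they overlap. So they fit into one sequence of atoms, with one sequence of markers. By (R2),
$$Dg(x_\tau)=Df(x_\tau)\big(\Id+B_0(x_\tau)\big)+O(w_0).$$
Hence the product of the $A_\tau$ along a column is close to the corrected product designed above. The error tends to zero with $w_0$ and $\eta_*$, as columns have length less than $2N$. Lemma~\ref{LemJunction}(2) gives item (3). Incomplete columns at the ends only change $C_*$.

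Finally, take the neighborhood in item (4) so small that it misses the slabs of half the width and the cutoff equals $1$ on it. On a connected subset of diameter at most $w$ the word is constant. Also, for each $i$, either $v_i$ vanishes or $w\varsigma(\psi_i/w)-\psi_i$ is constant. Thus $g$ agrees there with a map defined on a ball, whose $C^2$ norm is bounded independently of $w$ and $w_0$. This proves item (4).
\end{proof}

We now fix the ratio of the two scales. Choose, in this order,
\begin{itemize}
\item $L_1\ge R$ such that $\beta\lambda^{L_1}r\ge C_0Kw$;
\item a large integer $w_0/w$, such that $w_0\ge C_0(\mu^{L_1+n_0}r+Kw)$;
\item $L_2\ge R$ such that $\beta\lambda^{L_2}r\ge C_0K(w+K'w_0)$.
\end{itemize}
These conditions involve only ratios. We can therefore take $w$ so small that Lemma~\ref{LemForward} holds with $L=\max\{L_1,L_2\}+n_0$, and that $r$ is as small in terms of $C_*$ and $\kappa$ as Claim~\ref{ClaimBack} below requires. From now on $w$, $g$ and $G$ are fixed.

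For a compact set $G'$, let $\Inv(g',G')=\bigcap_{n\in\ZZ}g'^n(G')$. Put $X=\Inv(g,G)$. By Proposition~\ref{PropDom}(3), $X$ has a continuous dominated splitting into lines
$$E_1\oplus\cdots\oplus E_d.$$
By the uniqueness of dominated splittings, $E_1\oplus\cdots\oplus E_u$ is the strong unstable bundle. The same holds on $\Inv(g',G)$ for $g'$ close to $g$, and that set is then contained in a small neighborhood of $X$.

\section{Avoiding the slabs}\label{SecAvoid}

The later ripples use a second comb, adapted to the weakest strong unstable line $E_u$. Cover $X$ by finitely many small open sets, whose closures have multiplicity at most $d+1$. On each of them choose $d$ coordinate functions $\psi_i$ such that
\begin{equation}\label{EqFine}
\|d\psi_i\|\le2\quad\text{and}\quad|d\psi_i(e)|\ge1/2
\end{equation}
for the unit vectors $e\in E_u$ at nearby points of $X$. This is possible, since there are bases of covectors arbitrarily close to any given covector. We obtain the {\bf\em fine comb} over $X$. A sufficiently small set meets at most $d(d+1)$ of its sets $V_i$.

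A {\bf\em hole of scale $s$} is either the union of the slabs of the fine comb at scale $s$, or a finite union of open balls of radius $\varepsilon s$ whose centers are at least $10s$ apart.

\begin{Proposition}\label{PropAvoid}
There are $\delta_*,s_*>0$ with the following property. Let $h_1,\dots,h_p$, with $p\le d$, have sizes $(\delta_*,s_j)$ with $s_j\le s_*$. Let $H$ be a union of at most $2d$ holes of scales at most $s_*$. Then, for every $g'$ sufficiently $C^1$-close to $g\circ h_1\circ\cdots\circ h_p$, each $u$-disk contains a point whose $g'$-orbit eventually stays in $G\setminus H$.
\end{Proposition}

We will choose a sequence of plaques $\Delta^n$, at times $T_n=T_0+nn_0$, such that
$$g'^{-n_0}(\Delta^{n+1})\subset\Delta^n.$$
Holes of scale much smaller than $r$ cannot be avoided at the time when they are met. They are avoided later, when the preimage of the current plaque has become smaller than their scale. For this we need a backward counterpart of Lemma~\ref{LemForward}.

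If $\Delta$ is a plaque at time $T$ with center $x$, and $\tau\le T$, we write
$$\Delta_\tau=g'^{\tau-T}(\Delta),\qquad y_\tau=g'^{\tau-T}(y)\quad(y\in\Delta).$$
Let $d_\tau$ be the diameter of $\Delta_\tau$ for the distance along $g'^\tau(D)$. It is comparable to the diameter in $M$, and
$$\lambda d_\tau\le d_{\tau+1}\le\mu d_\tau.$$
Put $\beta'=\beta\mu^{-n_0}/100$.

\begin{Claim}\label{ClaimBack}
There is an integer $m$ such that, for $\delta_*$ and $s_*$ small enough, the following holds. Suppose that $T-t\ge m$, that $\Delta_\tau\subset G$ for $t-m\le\tau\le T$, and that
$$\eta=d_{C^1}(g',g\circ h_1\circ\cdots\circ h_p)$$
is small in terms of $T-t$. Then there are a nonzero linear form $\ell$ on $F=T_x\Delta$ and a unit vector $e\in T_{x_t}M$ such that
\begin{equation}\label{EqBack}
|y_t-x_t-\ell(\pi y)\,e|\le\beta'\|\ell\|r\quad\text{for all }y\in\Delta.
\end{equation}
Moreover, $|d\psi_i(e)|\ge1/4$ for each function of the fine comb such that $V_i$ meets $\Delta_t$.
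\end{Claim}

\begin{proof}
In this proof, implied constants may depend on $C_*$ and $\kappa$, but not on $w$, on the $s_j$, or on $T-t$.

Define $A_\tau$ by the chain rule for $g\circ h_1\circ\cdots\circ h_p$ at $x_\tau$, with one change: replace $Dh_j$ by the identity whenever $d_\tau>s_j$. If $d_\tau\le s_j$, the $C^2$ bound shows that $h_j$ differs from its linearization on $\Delta_\tau$ by $O(\delta_*d_\tau^2/s_j+d_\tau^2)$. If $d_\tau>s_j$, it differs from the identity by at most $\delta_*s_j$. Together with Proposition~\ref{PropDom}(4), this shows that the chords $z_\tau=y_\tau-x_\tau$ satisfy
\begin{equation}\label{EqErr}
|z_{\tau+1}-A_\tau z_\tau|\le\eta_\tau d_\tau,\qquad
\eta_\tau=O\Big(d_\tau+\eta+\delta_*\sum_j\min\Big\{\frac{d_\tau}{s_j},\frac{s_j}{d_\tau}\Big\}\Big).
\end{equation}
Since $d_\tau$ varies geometrically,
\begin{equation}\label{EqSum}
\sum_{t\le\tau<T}\eta_\tau=O\big(r+\delta_*+\eta(T-t)\big).
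\end{equation}

For small $\delta_*$ and $s_*$, Proposition~\ref{PropDom}(3) applies to $(A_\tau)$. Let $F_\tau$ be the sum of its first $u$ lines. The $C^1$ bounds on the $h_j$ give the cruder estimate
$$|z_{\tau+1}-A_\tau z_\tau|=O(r+\delta_*+\eta)\,|z_\tau|.$$
The chords at time $t-m$ lie in the strong unstable cone. By domination, for $t\le\tau\le T$ they make with $F_\tau$ an angle that is arbitrarily small, if $m$ is large and $r,\delta_*,\eta$ are small. The same follows for the plane $F$ and $F_T$.

Let $z'_\tau$ be the component of $z_\tau$ in $F_\tau$. For $\tau\le\tau'$, let $\Phi_{\tau,\tau'}:F_{\tau'}\to F_\tau$ be the inverse of $A_{\tau'-1}\cdots A_\tau$, and put $b_\tau=\|\Phi_{\tau,T}|_{E_u}\|$. The line $E_u$ is the least expanded one in $F_\tau$, so
$$\|\Phi_{\tau,\tau'}\|=O(b_\tau/b_{\tau'}).$$
Solving \eqref{EqErr} backward gives
\begin{equation}\label{EqDuhamel}
|z'_\tau-\Phi_{\tau,T}z'_T|=O\Big(b_\tau\sum_{\tau\le i<T}\eta_i\,\frac{d_i}{b_i}\Big).
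\end{equation}
Therefore $Q=\max_{t\le\tau\le T}d_\tau/b_\tau$ satisfies $Q=O(r+Q\sum_i\eta_i)$. By \eqref{EqSum}, $Q=O(r)$. So the right side of \eqref{EqDuhamel} at $\tau=t$ is an arbitrarily small multiple of $b_tr$.

By domination,
$$\Phi_{t,T}z'_T=b_t\big(\omega(z'_T)\,e+O(\kappa^{T-t}r)\big),$$
where $e$ is a unit vector of $E_u$ at time $t$, and $\omega$ is the $E_u$-coordinate at time $T$. The norm of $\omega$ on $F_T$ is at least $1$. Also, $z'_T$ and $\pi y$ differ by an arbitrarily small multiple of $r$. Thus \eqref{EqBack} holds with $\ell=b_t\,\omega|_F$. The smallness required of $r$ depends only on $C_*$, $\kappa$ and $\beta'$, as announced in Section~\ref{SecDom}.

As $m\to\infty$ and $\delta_*,s_*,\eta\to0$, the orbit segment around $x_t$ accumulates on $g$-orbits in $X$, and its splitting accumulates on the dominated splitting of $X$. Hence $e$ is close to $E_u$ at a nearby point of $X$. The last assertion follows from \eqref{EqFine}.
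\end{proof}

\begin{proof}[Proof of Proposition~\ref{PropAvoid}]
Start with any plaque $\Delta^0$ at a large time $T_0$. Given $\Delta^n$, we specify some thin subsets of it, called \emph{tasks}, and choose $\Delta^{n+1}$ so that its preimage misses them.

This is possible if there are at most $Cn_0$ tasks. Indeed, take $y$ in the concentric ball of radius $r/2$. The plaque centered at $g'^{n_0}(y)$ pulls back into the ball of radius $\beta r$ around $y$. In the coordinate $\pi$, each task excludes a proportion at most $C\beta$ of the points $y$. By \eqref{EqConst}, some $y$ remains.

\smallskip
\noindent\emph{Tasks in the future.} For each $1\le t\le n_0$ we exclude the points $y\in\Delta^n$ for which one of the following holds:
\begin{enumerate}
\item[(a)] $g'^t(y)$ belongs to the coarse slabs $S(w)$;
\item[(b)] $g'^{t+L_1}(y)$ is within $2Kw$ of $\Sigma$;
\item[(c)] $g'^{t+L_2}(y)$ is within $2K(w+K'w_0)$ of $\Pi$.
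\end{enumerate}
In (a), the image of the plaque has diameter at most $2w/C_0$, so it meets at most one slab of each function $\psi_i$. In (b), by the choice of $w_0$, it comes close to at most one wall of each $\psi_i$. In (c), it comes close to at most one point of $\Pi$, because $w$ is small.

So each condition is covered by boundedly many conditions of the form
$$|\psi_i\circ g'^{t'}-a|\le\rho,$$
where $\rho$ is $\varepsilon w$, $CKw$ or $CK(w+K'w_0)$, respectively. By the choices of $\varepsilon$, $L_1$ and $L_2$, we have $\rho\le\beta\lambda^{t'}r/C$ in each case, with $C$ the constant of Lemma~\ref{LemForward}. That lemma shows that these sets are thin. There are at most $Cn_0$ of them.

Put $T_*=T_0+\max\{L_1,L_2\}+R+1$. By Proposition~\ref{PropDom}(2), the tasks of the previous rounds guarantee that
$$\Delta^n_\tau\subset G\quad\text{for }T_*\le\tau\le T_n.$$

\smallskip
\noindent\emph{Tasks in the past.} Fix one of the holes, of scale $s$, and a time $t\ge T_*+m$. For $T_n\ge t$, let $d_t(n)$ be the diameter of $\Delta^n_t$. In the first round with $T_n\ge t$ it is at least $r\mu^{-n_0}$, and it tends to zero as $n$ grows. We say that $t$ is \emph{due} in the first round $n$ for which $d_t(n)\le s/10$. If $s_*$ is small, then $T_{n-1}-t\ge m$ for this $n$. Also, $T_n-t$ is bounded in terms of $s$. So Claim~\ref{ClaimBack} applies to $\Delta^{n-1}$ and to $\Delta^n$, once $g'$ is close enough to $g\circ h_1\circ\cdots\circ h_p$.

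The preimage of $\Delta^n$ in $\Delta^{n-1}$ contains a ball of radius $r\mu^{-n_0}$. Applying \eqref{EqBack} to $\Delta^{n-1}$, we get $d_t(n)\ge d_t(n-1)/(C\mu^{n_0})$. Hence, when $t$ is due,
\begin{equation}\label{EqDue}
\frac{s}{C\mu^{n_0}}\le d_t(n)\le\frac{s}{10}.
\end{equation}
Since $d_{t+1}(n)\ge\lambda d_t(n)$, at most $Cn_0$ times are due in one round for this hole.

When $t$ is due, we exclude the points $y\in\Delta^n$ such that $y_t$ is in the hole. By the upper bound in \eqref{EqDue}, $\Delta^n_t$ meets at most one ball, or at most one slab for each of at most $d(d+1)$ functions $\psi_i$. Apply \eqref{EqBack} to $\Delta^n$. The lower bound in \eqref{EqDue} gives $\|\ell\|r\ge s/(C\mu^{n_0})$, and hence
$$\varepsilon s\le \frac{C}{C_0^2}\,\beta\|\ell\|r.$$
For a slab, evaluate $\psi_i$ on \eqref{EqBack} and use $|d\psi_i(e)|\ge1/4$. The second order term is negligible because $s_*$ is small. For a ball, take the scalar product with $e$. In both cases the excluded set is thin. Summing over the at most $2d$ holes gives at most $Cn_0$ tasks.

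\smallskip
None of the constants $C$ above depends on $n_0$. So the construction continues forever. The nested compact sets $g'^{-T_n}(\Delta^n)$ have a common point in the given $u$-disk. Its orbit is in $G\setminus H$ at all times $t\ge T_*+m$.
\end{proof}

\section{Removing the neutral exponents}\label{SecNeutral}

For an ergodic measure $\nu$ supported on $\Inv(g',G)$, let $\lambda_j(\nu)$ be its Lyapunov exponent along $E_j$. Recall that a one-dimensional continuous invariant bundle over a compact invariant set is uniformly expanded if and only if its exponent is positive for all ergodic measures.

Suppose that $G'\subset G$ is compact and that $E_1\oplus\cdots\oplus E_k$ is uniformly expanded on $\Inv(\hat g,G')$, for some $\hat g$ close to $g$. Then there is a $C^1$-neighborhood $\cn$ of $\hat g$ whose elements share an invariant, uniformly expanded $k$-dimensional cone field near that set. For $g'\in\cn$, each $y\in\Inv(g',G')$ has a local unstable disk $D^k_{g'}(y)$, of uniform size and tangent to this cone field. We use the following properties.
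\begin{enumerate}
\item[(U1)] For fixed $g'$, the disk $D^k_{g'}(y)$ depends continuously on $y$ in the $C^1$ topology.
\item[(U2)] Suppose that $\omega_{g'}(x)\subset G'$, that $V$ is a neighborhood of $x$, and that $y\in\omega_{g'}(x)$. Then $D^k_{g'}(y)$ is a limit of disks contained in forward iterates of $V$.
\item[(U3)] If $g'_n\in\cn$ converges to $\hat g$ in the $C^0$ topology, and $y_n\in\Inv(g'_n,G')$ converges to $y$, then $D^k_{g'_n}(y_n)$ converges to $D^k_{\hat g}(y)$ in the $C^0$ topology.
\end{enumerate}
The first two are standard consequences of the graph transform; for (U2), iterate a small disk tangent to the cone through a late iterate of $x$. For (U3), the disks are uniformly Lipschitz graphs. Any limit is a graph whose points have backward $\hat g$-orbits that approach that of $y$ exponentially, with differences in the cone. By domination there is only one such graph, namely $D^k_{\hat g}(y)$.

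We say that a parametrized disk {\bf\em crosses} a set if every continuous map sufficiently $C^0$-close to the parametrization meets that set. We also need the following form of Katok's theorem \cite{Ka}; see \cite[Section 2]{BCS}.

\begin{theorem}[Katok]
Let $\nu$ be an ergodic measure of a $C^2$ diffeomorphism of $M$, with $k$ positive and $d-k$ negative Lyapunov exponents, $0<k<d$. Then there is a hyperbolic periodic orbit $\co$ of unstable dimension $k$ such that the Pesin unstable manifold of $\nu$-almost every point has a transverse intersection with $W^s(\co)$.
\end{theorem}

Proposition~\ref{PropStep} below is the inductive step. An orbit that expands $k$ directions is either captured by one of finitely many stable manifolds, or made to expand one more direction.

\begin{Proposition}\label{PropStep}
Let $u\le k<d$. Let $g_k$ be a $C^\infty$ map close to $g$, and let $G_k\subset G$ be a compact set such that $E_1\oplus\cdots\oplus E_k$ is uniformly expanded on $\Inv(g_k,G_k)$. Then there are
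\begin{itemize}
\item a ripple $h_k$ of size $(\delta_*,s)$, with $s\le s_*$, arbitrarily $C^1$-close to the identity,
\item a finite family $\cp_k$ of hyperbolic periodic orbits of $g_{k+1}=g_k\circ h_k$,
\item a union $H_k$ of two holes of scales at most $s_*$, containing these orbits, and an open set $J_k$,
\end{itemize}
with the following properties, where $G_{k+1}=G_k\setminus(H_k\cup J_k)$.
\begin{enumerate}
\item $E_1\oplus\cdots\oplus E_{k+1}$ is uniformly expanded on $\Inv(g_{k+1},G_{k+1})$.
\item If $g'$ is $C^1$-close to $g_{k+1}$ and $y\in\Inv(g',G_k)\cap J_k$, then for some $n\ge0$ the disk $D^k_{g'}(g'^{-n}y)$ crosses the stable manifold of the continuation of an orbit of $\cp_k$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $\cn$ be a neighborhood of $g_k$ as above, as small as we wish, and put $Y=\Inv(g_k,G_k)$. By (R1) and (R3), we can fix $\gamma\in(0,1)$ with the following property. For any fixed coefficient of norm at most $\gamma$, the ripples $h$ of the fine comb at small scales $s$ have size $(\delta_*,s)$, and the maps $g_k\circ h$ lie in a smaller ball well inside $\cn$.

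\smallskip
\noindent\emph{The periodic orbits.} Let $Y^+$ be the set of $y\in Y$ such that, for some $n\ge0$, the interior of $D^k_{g_k}(g_k^{-n}y)$ has a transverse intersection with the stable manifold of a hyperbolic periodic orbit of unstable dimension $k$. This set is invariant, and it is open in $Y$ by (U1).

Let $\nu$ be an ergodic measure on $Y$ with $\lambda_{k+1}(\nu)<0$. It is hyperbolic with $k$ positive exponents, and the Pesin unstable manifold of a typical point $y$ is $\bigcup_ng_k^n(D^k_{g_k}(g_k^{-n}y))$. By Katok's theorem, $\nu(Y^+)=1$. Hence $\lambda_{k+1}\ge0$ for every ergodic measure on the compact invariant set $Y^-=Y\setminus Y^+$.

Let $J_k$ be the complement in $M$ of a small closed neighborhood of $Y^-$; if $Y^-$ is empty, take $J_k=M$. By compactness of the space of measures, we can take this neighborhood so small that
\begin{equation}\label{EqAlmost}
\int\log\|Dg_k|_{E_{k+1}}\|\,d\nu>-\tfrac12\log(1+\gamma)
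\end{equation}
for every invariant probability measure $\nu$ supported on $Y\setminus J_k$. The set $\overline{J_k}\cap Y$ is a compact subset of $Y^+$. So finitely many periodic orbits provide the transverse intersections for all its points. They form $\cp_k$.

\smallskip
\noindent\emph{The ripple.} Choose $s'\le s_*$ so small that the points of these orbits are at least $10s'$ apart. Let $H'$ be the union of the balls of radius $\varepsilon s'$ around them. Take a smooth function $\varphi:M\to[0,1]$ that vanishes near the orbits and equals $1$ outside $H'$.

Let $h^s$ be the ripple of the fine comb with coefficient $\gamma\varphi\Id$ at scale $s$. Put
$$g^s=g_k\circ h^s,\qquad H^s=H'\cup S(s).$$
Then $g^s\to g_k$ in the $C^0$ topology as $s\to0$, and $g^s=g_k$ on a fixed neighborhood of the orbits of $\cp_k$. By (R2), outside $H^s$ and near $X$,
\begin{equation}\label{EqScalar}
Dg^s=(1+\gamma)Dg_k+o(1)\quad\text{uniformly as }s\to0.
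\end{equation}
We claim that $h_k=h^s$ and $H_k=H^s$ work for all small $s$.

\smallskip
\noindent\emph{Item (1).} Suppose that, along a sequence $s\to0$, there are ergodic measures $\nu_s$ of $g^s$ on $G_k\setminus(H^s\cup J_k)$ with $\lambda_{k+1}(\nu_s)\le0$. Let $\nu$ be a limit of them. It is $g_k$-invariant and supported on $Y\setminus J_k$.

The splittings over the supports of the $\nu_s$ are uniformly dominated. By \eqref{EqScalar}, their limits are dominated splittings for $(1+\gamma)Dg_k$, so they coincide with the splitting of $g_k$. Therefore
$$\lambda_{k+1}(\nu_s)\to\log(1+\gamma)+\int\log\|Dg_k|_{E_{k+1}}\|\,d\nu.$$
This limit is positive by \eqref{EqAlmost}, a contradiction. So $E_{k+1}$ is uniformly expanded for small $s$, and so are the lines that dominate it.

\smallskip
\noindent\emph{Item (2).} If it fails along a sequence $s_i\to0$, there are maps $g'_i$ with $d_{C^1}(g'_i,g^{s_i})\to0$ and points $y_i\in\Inv(g'_i,G_k)\cap J_k$ for which the conclusion fails. We may assume that $y_i\to y\in\overline{J_k}\cap Y$. There are $n,n'\ge0$ and $\co\in\cp_k$ such that
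$$g_k^{n'}\big(D^k_{g_k}(g_k^{-n}y)\big)$$
meets a small local stable manifold of $\co$ transversally.

Near $\co$, the maps $g'_i$ converge to $g_k$ in the $C^1$ topology. So the corresponding local stable manifolds converge in the $C^1$ topology. By (U3), the disks $g_i'^{n'}(D^k_{g'_i}(g_i'^{-n}y_i))$ converge in the $C^0$ topology to the disk above. The two disks have complementary dimensions, and a transverse intersection has nonzero local degree. Hence it persists under $C^0$-small changes. It follows that, for large $i$, the disk $D^k_{g'_i}(g_i'^{-n}y_i)$ and all maps close to it meet the stable manifold of the continuation of $\co$. This is a contradiction.
\end{proof}

\section{Proofs of the main theorems}\label{SecProofs}

\begin{proof}[\bf Proof of Theorem~\ref{MainA}]
Start with $g_u=g$ and $G_u=G$, and apply Proposition~\ref{PropStep} for $k=u,\dots,d-1$. Each time, take the ripple so small that $g_{k+1}$ remains in all the $C^1$-neighborhoods chosen before, and that the periodic orbits already chosen persist inside their holes. We obtain
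$$g_d=g\circ h_u\circ\cdots\circ h_{d-1},\qquad H=H_u\cup\cdots\cup H_{d-1},\qquad\cp=\cp_u\cup\cdots\cup\cp_{d-1}.$$
The map $g_d$ is within $\delta$ of $f$. On a $C^1$-neighborhood of $g_d$ all of the following hold:
\begin{itemize}
\item the conclusion of Proposition~\ref{PropAvoid} for the set $H$;
\item item (2) of Proposition~\ref{PropStep} for each $k$;
\item the continuations of the orbits of $\cp$ lie in $H$;
\item the whole tangent bundle is uniformly expanded on $\Inv(g',G_d)$.
\end{itemize}
By the last property, $\Inv(g',G_d)$ is a finite union of repelling periodic orbits, possibly empty.

Let $g'$ be in this neighborhood, and let $V\subset U$ be a nonempty open set. We must show that $V$ meets the stable manifold of an orbit of $\cp$. After iterating and shrinking $V$, we may assume that it is contained in $\interior W$ and misses $\Inv(g',G_d)$.

Proposition~\ref{PropAvoid}, applied to a $u$-disk in $V$, gives $x\in V$ such that
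$$Z=\omega_{g'}(x)\subset G\setminus H.$$
An orbit that converges to a repelling periodic orbit lies in it. So $Z\not\subset G_d$. Let $k<d$ be the largest index with $Z\subset G_k$. As $Z$ misses $H_k$ and is not contained in $G_{k+1}$, it contains a point $y\in J_k$.

By Proposition~\ref{PropStep}(2), for some $n\ge0$ the disk $D^k_{g'}(g'^{-n}y)$ crosses the stable manifold of an orbit of $\cp$. Since $g'^{-n}y\in Z$, property (U2) shows that this disk is a limit of disks contained in iterates of $V$. Hence $V$ meets that stable manifold.

The maps $f$ considered are dense in $\PH(U)$, and $\delta$ is arbitrarily small. We take for $\cd$ the union of all the neighborhoods just constructed.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{MainB}]
A trapping region contained in $U$ meets some $W^s(\co_j)$, and so it contains $\co_j$. As there are finitely many $\co_j$, the intersection of a decreasing sequence of trapping regions contains one of them. This applies to quasi-attractors, and distinct quasi-attractors are disjoint.

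Let $A\subset U$ be a topological attractor. The Borel set $\beta_f(A)\cap U$ is not meager, so it is residual in some nonempty open set $V\subset U$. After shrinking $V$, a single $W^s(\co_j)$ is dense in $V$. The set of points whose $\omega$-limit set contains $\co_j$ is a $G_\delta$ containing $W^s(\co_j)$. So it is residual in $V$ and meets $\beta_f(A)$. Hence $\co_j\subset A$, which proves item (1).

For item (2), recall from the previous proof that the open set $H$ contains all the $\co_j$. Also, a dense set of points of $U$ have orbits that eventually stay outside $H$. Take a continuous function $\varphi:M\to[0,1]$ equal to $1$ on the orbits $\co_j$ and to $0$ outside $H$. The sets
$$\Big\{x\,;\,\limsup_n\frac1n\sum_{i=0}^{n-1}\varphi(f^ix)=1\Big\}
\quad\text{and}\quad
\Big\{x\,;\,\liminf_n\frac1n\sum_{i=0}^{n-1}\varphi(f^ix)=0\Big\}$$
are $G_\delta$ sets, and both are dense in $U$. Every point in their intersection has historic behavior.
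\end{proof}

For the remaining statements we use the following generic properties, due to Bonatti and Crovisier \cite{BC}. The first builds on work of Morales and Pacifico \cite{MP}.

\begin{theorem}[Bonatti--Crovisier]
For $f$ in a residual subset of $\Diff^1(M)$, the $\omega$-limit set of a generic point of $M$ is a quasi-attractor, and every chain recurrence class that contains a periodic orbit is the homoclinic class of that orbit.
\end{theorem}

\begin{proof}[\bf Proof of Theorem~\ref{MainC}]
Take $f\in\cd$ with the two properties above. By Theorem~\ref{MainB}, there are finitely many quasi-attractors $A_1,\dots,A_k$ in $U$. Each contains a periodic orbit, so it is a homoclinic class.

Choose disjoint trapping regions $U_j$ with $A_j\subset U_j\subset U$, and put $B_j=\bigcup_{n\ge0}f^{-n}(U_j)$. These open sets are disjoint. For a generic $x\in U$, the set $\omega_f(x)$ is one of the $A_j$, and then $x\in B_j$. This gives items (1) and (2).

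In particular, $\beta_f(A_j)$ is residual in $B_j$, while $\beta_f(A')\cap B_j$ is meager for every compact $A'\subsetneq A_j$. So $A_j$ is a topological attractor.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{MainD}]
Consider the countable family of finite unions of elements of a countable basis of $M$. For each $U$ in this family, remove from $\Diff^1(M)$ the meager set of maps in $\PH(U)$ for which Theorem~\ref{MainB} or Theorem~\ref{MainC} fails. A residual set remains.

Let $f$ belong to it, and let $A$ be a partially hyperbolic quasi-attractor. Partial hyperbolicity extends to all invariant sets in a neighborhood of $A$. So $A$ has a trapping neighborhood $U'$ with $\Lambda_f(U')$ partially hyperbolic. Choose $U$ in the family with $f(\overline{U'})\subset U\subset U'$. Then $f\in\PH(U)$, and $A$ is one of the sets $A_j$ in the proof of Theorem~\ref{MainC}. The neighborhood $U_j$ has the required properties.
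\end{proof}

\section{Appendix}

\subsection{Gaps between singular values}
All spaces in this subsection are Euclidean of dimension $d$. We denote the singular values of an isomorphism by $\sigma_1\ge\cdots\ge\sigma_d$.

\begin{Lemma}\label{LemGaps}
Given $\gamma>0$ and $\Gamma>1$, there is $N$ with the following property. For any $n\ge N$ and any composable isomorphisms $A_1,\dots,A_n$, there are automorphisms $B_i$ with $\|B_i-\Id\|\le\gamma$ such that
$$P=A_nB_n\cdots A_1B_1$$
satisfies $\sigma_j(P)\ge\Gamma\sigma_{j+1}(P)$ for all $j<d$.
\end{Lemma}

\begin{proof}
Start with $B_i=\Id$, and change $B_1$ arbitrarily little so that $P$ has simple singular values. Let $a_1,\dots,a_d$ be its orthonormal right singular vectors, and let $\mathcal F$ be the flag that they span in this order.

Put $P_i=A_iB_i\cdots A_1B_1$ and $P_0=\Id$. Let $H_i$ be the symmetric operator with eigenvalue $-j$ on the $j$-th vector of an orthonormal basis adapted to the flag $P_{i-1}\mathcal F$. These operators depend smoothly on $(B_1,\dots,B_n)$ as long as the singular values of $P$ are simple. Consider the differential equation
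$$\dot B_i=B_iH_i,\qquad1\le i\le n.$$
Along a solution, $\dot P=PT$, where
$$T=\sum_{i=1}^nP_{i-1}^{-1}H_iP_{i-1}.$$
Each summand preserves $\mathcal F$, and its $j$-th diagonal entry is $-j$. Hence
$$\frac{d}{dt}\log\sigma_j(P)=\langle a_j,Ta_j\rangle=-nj.$$
So each ratio $\sigma_j/\sigma_{j+1}$ is multiplied by $e^{nt}$ in time $t$. In particular the singular values remain simple. As $\|H_i\|\le d$, the solution exists for all $t\ge0$.

Stop at a time $t>0$ with $e^{dt}-1<\gamma/2$, and take $N$ with $e^{Nt}\ge\Gamma$.
\end{proof}

Suppose that $P$ has simple singular values. Let $S_k(P)$ be the span of its last $d-k$ right singular vectors, and let $U_k(P)$ be the image of the span of the first $k$.

\begin{Lemma}\label{LemJunction}
Given $\gamma>0$, there are $\alpha>0$ and $\Gamma>1$ with the following properties.
\begin{enumerate}
\item For any composable $P,P'$ with simple singular values, there is a rotation $\Theta$ with $\|\Theta-\Id\|\le\gamma$ such that
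$$\angle\big(U_k(P),S_k(P'\Theta)\big)\ge\alpha\quad\text{for all }k<d.$$
\item Let $(P_m)$ be a sequence of isomorphisms, uniformly bounded together with their inverses. Suppose that $\sigma_k(P_m)\ge\Gamma\sigma_{k+1}(P_m)$ and $\angle(U_k(P_m),S_k(P_{m+1}))\ge\alpha$ for all $k<d$ and all $m$. Then $(P_m)$, and every sequence close to it, has a dominated splitting into lines. The constants and the required closeness depend only on $\alpha$ and on the bounds.
\end{enumerate}
\end{Lemma}

\begin{proof}
Any two complete flags become transverse after an arbitrarily small rotation of one of them. Compactness of the space of pairs of flags gives item (1), since $S_k(P'\Theta)=\Theta^{-1}S_k(P')$.

Choose $\Gamma$ with $\Gamma\sin(\alpha/2)\tan(\alpha/4)\ge1$. Consider the cone of vectors making an angle at least $\alpha/2$ with $S_k(P_m)$. The map $P_m$ sends it into the set of vectors making an angle at most $\alpha/4$ with $U_k(P_m)$. These make an angle at least $3\alpha/4$ with $S_k(P_{m+1})$.

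So, for each $k$, we have a family of quadratic cones that is strictly invariant with a uniform margin, also for nearby sequences. The cone criterion \cite{BG,BDV} gives domination of every index $k$. For a finite sequence, the $j$-th line is the intersection of the forward image of a $j$-plane in the initial cone with the backward image of a $(d-j+1)$-plane outside the final cone of index $j-1$.
\end{proof}

\subsection{Markers}

\begin{Lemma}\label{LemMarkers}
Let $\ZZ$ be colored with $\chi$ colors, so that distinct integers of the same color are at least $N$ apart. There is a translation-invariant rule that marks some integers, with consecutive marks at distances between $N$ and $2N-1$. Whether $n$ is marked depends only on the colors in $[n-\chi N,n+\chi N]$.
\end{Lemma}

\begin{proof}
Go through the colors in order. At each stage, mark the integers of the current color that are at distance at least $N$ from all earlier marks. The marks are then at least $N$ apart, and every integer is at distance less than $N$ from a mark. Each stage enlarges the window of dependence by less than $N$ on each side.
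\end{proof}

\end{document}
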